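\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Fix}{Fix}

\title[Min-max minimal surfaces with index bounds]{Min-max minimal surfaces with free boundary and Morse index bounds in Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

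\begin{document}

\begin{abstract}
We prove that the width of a $k$-parameter family of surfaces in a closed Riemannian manifold, with free boundary on a submanifold, is the area of a branched minimal surface of total Morse index at most $k$. The metric, the codimension and the topological type are arbitrary, and after tightening every min-max sequence subconverges to such a surface. The topology of the slices may change with the parameter. Consequently, every closed Riemannian manifold of dimension $n\geq3$ contains a closed branched minimal surface of index at most $n-2$. We also treat the Plateau problem for rectifiable Jordan curves.

The main ingredient is that area satisfies the Palais--Smale condition up to bubbling. This follows from an inequality which bounds the area of a planar map by the square of the $L^1$ norm of its Laplacian.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

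\section{Introduction}

Let $\cN$ be a closed Riemannian manifold and let $\Gamma\subset\cN$ be a closed submanifold, possibly empty. Among surfaces whose boundary may slide along $\Gamma$, the critical points of area are the minimal surfaces that meet $\Gamma$ orthogonally. Morse theory predicts that a nontrivial $k$-parameter family of surfaces produces such a critical point, with area equal to the min-max value and with index at most $k$.

For disks, the problem goes back to Courant \cite{Cou}. Struwe \cite{Str} and Fraser \cite{Fra} found unstable solutions by the perturbation method of Sacks and Uhlenbeck \cite{SU}. Lin, Sun and Zhou \cite{LSZ}, and independently Laurain and Petrides \cite{LP}, adapted the harmonic replacement of Colding and Minicozzi \cite{CM} and showed that the min-max value is the total area of finitely many minimal disks and spheres. Y.~Sun \cite{Sun3} extended this to one-parameter families of higher genus. Pigati \cite{Pig} treated families of immersions of any compact oriented surface by Rivi\`ere's viscosity method. The theorems of \cite{LSZ,LP,Sun3,Pig} do not bound the index.

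In this paper we prove the prediction for all topological types, and for families in which the topological type varies. We use neither harmonic replacement nor a perturbed functional.

We now state the results. Let $\Sigma$ be a compact surface, orientable or not, and put
\[
\cM=\{u\in C^0\cap W^{1,2}(\Sigma,\cN):\ u(\partial\Sigma)\subset\Gamma\}.
\]
Let $X$ be a compact polyhedron of dimension at most $k$ and let $X_0\subset X$ be closed. A \emph{sweepout} is a continuous map $\beta:X\to\cM$. We write $\Omega_\beta$ for its homotopy class relative to $X_0$, and set
\[
W=\inf_{\gamma\in\Omega_\beta}\max_{x\in X}\area(\gamma(x)),\qquad W_0=\max_{x\in X_0}\area(\beta(x)),
\]
with $W_0=0$ if $X_0$ is empty. The number $W$ is the \emph{width}.

A \emph{branched minimal surface} is a weakly conformal harmonic map $v:\Sigma'\to\cN$, nonconstant on every component, from a compact and possibly disconnected surface with a conformal structure. It has \emph{free boundary} if it is smooth up to $\partial\Sigma'$, maps $\partial\Sigma'$ into $\Gamma$, and has conormal derivative orthogonal to $\Gamma$. We allow $\partial\Sigma'=\emptyset$. We write $\ind(v)$ for its Morse index for the area functional, summed over the components.

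We call $\Sigma'$ a \emph{pinching} of $\Sigma$ if it is obtained by cutting $\Sigma$ along finitely many disjoint two-sided circles and properly embedded arcs, collapsing each copy of these curves to a point, and discarding some components. Pinching increases neither the total genus nor the first Betti number mod $2$. A pinching of a disk is a union of disks and spheres.

\begin{thm}\label{T:main}
Suppose $W>W_0$. There are sweepouts $\gamma^j\in\Omega_\beta$ and continuous families $h^j_x$ of smooth metrics on $\Sigma$, with $\max_xE(\gamma^j(x),h^j_x)\to W$, that have the following property. Whenever $j_i\to\infty$ and $\area(\gamma^{j_i}(x_i))\to W$, a subsequence of $\gamma^{j_i}(x_i)$ bubble converges, and hence converges as varifolds, to a branched minimal surface $v:\Sigma'\to\cN$ with free boundary such that
\[
\Sigma'\text{ is a pinching of }\Sigma,\qquad \area(v)=W,\qquad \ind(v)\leq k .
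\]
Moreover, any sequence in $\Omega_\beta$ whose maximal areas tend to $W$ has a subsequence of slices that bubble converges to such a surface.
\end{thm}

\begin{rem}
\begin{enumerate}
\item Take $\Sigma=D$ and $X=[0,1]$, with constant maps at the endpoints. After composing with normalized conformal maps $D\to(D,h^j_x)$, which depend continuously on $x$ \cite{ES}, all the metrics are standard. We recover \cite[Theorem 0.1]{LSZ}, and we learn in addition that in every limit the indices of the disks and spheres add up to at most one.
\item The closest earlier index bounds are the following. For disks and the first nontrivial relative homotopy group, Gao and Zhu \cite{GZ} bound the sum of the energy indices of the limiting disks and spheres and prove an energy identity; they also allow prescribed mean curvature and contact angle. For families of immersions of a closed oriented surface, the bound $k$ follows from the work of Michelat \cite{Mic}, Rivi\`ere \cite{Riv} and Pigati--Rivi\`ere \cite{PR}. Y.~Sun treated one-parameter families of spheres, for generic metrics, and of tori \cite{Sun1,Sun2}. Theorem \ref{T:main} covers every surface with boundary and every min-max sequence of the tightened sweepouts. It bounds the area index, which is at least the energy index \cite{EM}.
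\item The bound $k$ is attained. In general one cannot require $v$ to be connected, or to have index plus nullity at least $k$. See the end of Section \ref{S:plateau}.
\end{enumerate}
\end{rem}

Our second result allows the topology to change. Let $M$ be a compact smooth manifold of dimension $k+2$, possibly with boundary. A \emph{slicing} of $M$ consists of a realization of $M$ as a smooth semialgebraic submanifold of a Euclidean space and a polynomial map $f:M\to\R^k$, such that the set $\cS$ of critical points of $f$ and of $f|_{\partial M}$ meets each fiber in a finite set. Every $M$ has a slicing (Lemma \ref{L:slicing}). Put $\Sigma_x^*=f^{-1}(x)\setminus\cS$. Given a smooth map $u_0:(M,\partial M)\to(\cN,\Gamma)$, define
\[
W=\inf_u\sup_{x\in\R^k}\area(u|_{\Sigma^*_x}),
\]
where $u$ ranges over the smooth maps of pairs homotopic to $u_0$.

\begin{thm}\label{T:vary}
Suppose $(u_0)_*[M]\neq0$ in $H_{k+2}(\cN,\Gamma;\Z_2)$. Then $W>0$, and there are maps $u^j$ homotopic to $u_0$ with $\sup_x\area(u^j|_{\Sigma_x^*})\to W$ that have the following property. Whenever $j_i\to\infty$ and the areas of the slices $u^{j_i}|_{\Sigma_{x_i}^*}$ tend to $W$, a subsequence of these slices converges as varifolds to a branched minimal surface $v:\Sigma'\to\cN$ with free boundary such that
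\[
\area(v)=W,\qquad\ind(v)\leq k,\qquad \dim H_1(\Sigma';\Z_2)\leq C(M,f).
\]
\end{thm}

Every class in $H_{k+2}(\cN,\Gamma;\Z_2)$ has the form $(u_0)_*[M]$, by Thom's theorem; see \cite{CF}. Thus any nonzero class produces a surface of index at most $k$. The choice $\Gamma=\emptyset$, $M=\cN$, $u_0=\mathrm{id}$ gives the following.

\begin{cor}\label{C:exist}
Every closed Riemannian manifold of dimension $n\geq3$ contains a closed branched minimal surface of Morse index at most $n-2$. Its genus is bounded by a constant that depends only on the underlying smooth manifold.
\end{cor}

Almgren \cite{Alm} proved that every closed manifold contains a stationary integral $2$-varifold. The existence of a branched minimal surface was known for $n=3$ \cite{Pit}, when the universal cover is not contractible \cite{SU}, and in the presence of an incompressible surface \cite{SY}. Cheng and Zhou \cite{CZ} recently proved it for $n=4$ and $n=5$, using families of maps from a fixed surface. We know of no earlier proof for $n\geq6$, even without the index bound.

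The method also applies to fixed boundaries.

\begin{thm}\label{T:plateau}
Let $\Gamma$ be a union of disjoint rectifiable Jordan curves in $\cN$, one for each component of $\partial\Sigma$. Let $\cM$ consist of the maps in $C^0\cap W^{1,2}(\Sigma,\cN)$ whose boundary values parametrize $\Gamma$ weakly monotonically. Then Theorem \ref{T:main} holds with the free boundary condition replaced by the following: $v$ is continuous on $\Sigma'$ and maps $\partial\Sigma'$ homeomorphically onto $\Gamma$. The index refers to variations supported in the interior.
\end{thm}

For $\Sigma=D$ the limit is exactly one disk spanning $\Gamma$, together with some spheres. Suppose that $\beta$ is a path between two minimal disks, that $W>W_0$, and that $\cN$ contains no branched minimal sphere, as happens in nonpositive curvature. Then we obtain a third disk, of area $W$ and index at most one. This settles the two points left open in \cite[Section 8]{LSZ}, namely monotonicity and rectifiable boundaries. The Euclidean mountain pass theorem is due to Morse--Tompkins \cite{MT} and Shiffman \cite{Shi}, and Ji and Wang \cite{JW} gave a version for manifolds without minimal spheres.

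\subsection*{Sketch of main ideas}
We regard the energy as a function of both the map and the conformal structure, and measure variations of the map in $L^\infty\cap W^{1,2}$. In this norm the energy has a uniform Taylor expansion. One explicit deformation then lowers every slice, unless that slice is almost critical and has almost no $(k+1)$-dimensional space of negative directions. The use of general position here comes from Lazer--Solimini \cite{LS}; see also \cite{FG,MN}.

The price is that the tension field of the remaining slices is small only in a very weak sense. Palais--Smale sequences for the energy can lose energy in necks \cite{Par}. We show that almost conformal ones cannot. The gradient of the planar Green's function satisfies an elementary cancellation, which gives $\area(w)\leq C\|\Delta w\|_{L^1}^2$. For an almost conformal, almost harmonic map this reads $E\leq CE^2+o(1)$. This one estimate yields both strong convergence, through the argument of Lions \cite{Lio}, and the absence of energy in necks.

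The deformation is local in the parameter, and points have zero capacity. For these two reasons, slices with isolated singularities can be treated like smooth ones.

\subsection*{Layout of the paper}
Section \ref{S:not} fixes notation and Section \ref{S:ineq} proves the area inequality. Section \ref{S:over} reduces Theorem \ref{T:main} to three statements, which are proved in Sections \ref{S:conf}, \ref{S:tight} and \ref{S:comp}. Section \ref{S:vary} proves Theorem \ref{T:vary}. Section \ref{S:plateau} proves Theorem \ref{T:plateau} and discusses optimality.

\section{Notations}\label{S:not}

We embed $\cN$ isometrically in $\R^L$. We write $J(u)=|\partial_1u\wedge\partial_2u|$ for the area density, and
\[
E(u,h)=\tfrac12\int|du|_h^2\,dA_h\geq\area(u).
\]
A \emph{slice} is a triple $(\Sigma,u,h)$, where $\Sigma$ is a compact surface, $u\in\cM$ and $h$ is a smooth metric. Only the conformal class of $h$ matters. All slices will have energy at most some $\Lambda$. Unless stated otherwise, constants $C$ depend only on $\cN,\Gamma,k,\Lambda$.

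\subsection*{Variations}
Let $P_{\cN}(y):\R^L\to T_y\cN$ be the orthogonal projection. Choose linear maps $P_\Gamma(y):\R^L\to T_y\cN$, smooth in $y\in\cN$, that equal the orthogonal projection onto $T_y\Gamma$ when $y\in\Gamma$. For $\xi=(\xi',\xi'')\in\R^{2L}$, let $\Phi(\cdot,\xi)$ be the time-one flow of the vector field $P_\Gamma\xi'+P_{\cN}\xi''$. It preserves $\Gamma$ if $\xi''=0$.

A \emph{variation} of a slice is a pair $\om=(\xi,B)$. Here $\xi\in C^0\cap W^{1,2}(\Sigma,\R^{2L})$ satisfies $\xi''=0$ on $\partial\Sigma$, and $B$ is a smooth field of endomorphisms of $T\Sigma$. Put
\[
\|\om\|=\|\xi\|_\infty+\|d\xi\|_2+\|B\|_\infty,\qquad
F(\om)=E\big(\Phi(u,\xi),\,h(e^B\cdot,e^B\cdot)\big).
\]
Let $\ell(\om)$ and $Q(\om)$ be the first and second derivatives of $s\mapsto F(s\om)$ at $s=0$.

Suppose $\|\om\|\leq1$ and $0\leq s\leq1$. For $p=1,2,3$, the $p$-th derivative in $s$ of the integrand of $F(s\om)$ is bounded by
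\[
C\big(\|\om\|^p|du|^2+\|\om\|^{p-1}|du||d\xi|+\|\om\|^{(p-2)_+}|d\xi|^2\big).
\]
Hence
\begin{equation}\label{E:taylor}
|\ell(\om)|\leq C\|\om\|,\quad |Q(\om)|\leq C\|\om\|^2,\quad
|F(\om)-F(0)-\ell(\om)-\tfrac12Q(\om)|\leq C\|\om\|^3 .
\end{equation}
Similarly,
\begin{equation}\label{E:close}
\|\Phi(u,\xi)-u\|_\infty+\|d(\Phi(u,\xi)-u)\|_2\leq C\|\om\|.
\end{equation}

We measure the failure of criticality and of the index bound by
\begin{align*}
b_1&=\sup\{\ell(\om):\|\om\|\leq1\},\\
b_2&=\sup\big(\{0\}\cup\{\delta>0:\ Q\leq-\delta\|\cdot\|^2\text{ on some }(k+1)\text{-dimensional space}\}\big).
\end{align*}
Neither number changes if we use only smooth variations supported away from a given finite set. Indeed, multiplication by logarithmic cutoffs followed by smoothing changes $\ell$ and $Q$ arbitrarily little on a given finite-dimensional space, and increases the norm arbitrarily little.

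Let $Y\in C^0\cap W^{1,2}$ be tangent to $\cN$ along $u$ and tangent to $\Gamma$ on $\partial\Sigma$. It is the velocity of the variation
\begin{equation}\label{E:xiY}
\xi(Y)=(Y,\ Y-P_\Gamma(u)Y).
\end{equation}
Therefore
\begin{equation}\label{E:first}
\Big|\int\langle du,dY\rangle\Big|\leq Cb_1\big(\|Y\|_\infty+\|dY\|_2\big).
\end{equation}

\subsection*{Convergence and index}
\begin{defi}
Slices $(\Sigma,u_j,h_j)$ \emph{bubble converge} to $v:(\Sigma',h')\to\cN$ if there are a finite set $Z\subset\Sigma'$, open sets $\Omega_j$ exhausting $\Sigma'\setminus Z$, and embeddings $\phi_j:\Omega_j\to\Sigma$ with $\phi_j^{-1}(\partial\Sigma)=\Omega_j\cap\partial\Sigma'$, such that:
\begin{itemize}
\item the conformal classes of $\phi_j^*h_j$ converge locally uniformly to that of $h'$;
\item $u_j\circ\phi_j\to v$ in $W^{1,2}_{loc}(\Sigma'\setminus Z)$;
\item $E(u_j,h_j)\to E(v,h')$.
\end{itemize}
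\end{defi}

The pairing of the varifold of $u$ with a test function is the integral of a continuous function of $(u,du)$ that is homogeneous of degree two in $du$. So bubble convergence implies varifold convergence. For the same reason, varifold limits are unchanged if $u_j$ is altered by $o(1)$ in the norm of \eqref{E:close}. So are bubble limits.

The index $\ind(v)$ is the largest dimension of a space of smooth sections $Y$ of $v^*T\cN$, compactly supported in $\{dv\neq0\}$ and tangent to $\Gamma$ on $\partial\Sigma'$, on which the second variation of area is negative definite. By logarithmic cutoffs, we may also require the supports to avoid any given finite set. In particular this is the usual index of the Jacobi operator of the branched immersion.

\section{An area inequality for planar maps}\label{S:ineq}

Let $K(x)=x/(2\pi|x|^2)$ be the gradient of the Green's function of $\R^2$. The following inequality is elementary. It is akin to the isoperimetric inequality for conformal maps, and to the $\Phi$-inequalities of Maz'ya and Stolyarov \cite{Sto}.

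\begin{thm}\label{T:ineq}
Let $w\in W^{1,2}(\R^2,\R^q)$ have compact support, and suppose that
\begin{equation}\label{E:hyp}
\Big|\int\nabla w\cdot\nabla\zeta\Big|\leq a\|\zeta\|_\infty+\delta\|\nabla\zeta\|_2\qquad\text{for all }\zeta\in C_c^\infty(\R^2).
\end{equation}
Then each component satisfies $\nabla w^i=K*\mu^i+G^i$, where $\mu^i$ is a measure of total variation at most $a$ and $\|G^i\|_2\leq\delta$. Moreover,
\[
\int J(w)\leq C_q\big(a^2+\delta^2+\delta\|\nabla w\|_2\big).
\]
\end{thm}

\begin{proof}
Embed $C_c^\infty$ in $C_0\oplus L^2$ by $\zeta\mapsto(\zeta,\nabla\zeta)$. The Hahn--Banach theorem gives $\Delta w^i=\mu^i+\Div G^i$ with the stated bounds. By projecting orthogonally, we may assume that $G^i$ is a gradient. The field $\nabla w^i-G^i-K*\mu^i$ has no curl and no divergence, and its averages over large disks tend to zero. So it vanishes.

The integral
\begin{equation}\label{E:kernel}
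I(y,z)=\int_{\R^2}|K(x-y)\wedge K(x-z)|\,dx
\end{equation}
is zero if $y=z$. For $y\neq z$ it is invariant under similarities, so it equals
\[
I_0=\frac1{4\pi^2}\int_{\R^2}\frac{|x_2|}{|x|^2\,|x-(1,0)|^2}\,dx .
\]
The integrand is bounded near each singular point by a multiple of the inverse distance, and it is $O(|x|^{-3})$ at infinity. Hence $I_0<\infty$. By Fubini's theorem,
\[
\int|K*\mu^i\wedge K*\mu^l|\leq I_0a^2 .
\]
Finally, $J(w)\leq\sum_{i<l}|\nabla w^i\wedge\nabla w^l|$. The terms containing $G^i$ or $G^l$ are estimated by the Cauchy--Schwarz inequality, using $\|K*\mu^i\|_2\leq\|\nabla w\|_2+\delta$.
\end{proof}

\section{Overview of the variational approach}\label{S:over}

The first step replaces area by energy.

\begin{thm}\label{T:conf}
For every sweepout $\gamma$ and every $\eta>0$ there is a continuous family of smooth metrics $h_x$ with $E(\gamma(x),h_x)\leq\area(\gamma(x))+\eta$ for all $x\in X$.
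\end{thm}

We formulate the tightening step so that the domain may depend on the parameter.

\begin{defi}\label{D:family}
A \emph{family of slices} over $X$ consists of slices $(\Sigma_x,u_x,h_x)$ of energy at most $\Lambda$, a vector space $\cV$, and linear maps from $\cV$ to the variations of each slice, such that:
\begin{enumerate}
\item for each $\om\in\cV$, the numbers $\|\om\|_x$, $\ell_x(\om)$ and $Q_x(\om)$ are continuous in $x$;
\item for each $x$, the image of $\cV$ contains all smooth variations supported away from some finite subset of $\Sigma_x$.
\end{enumerate}
\end{defi}

\begin{thm}\label{T:tight}
Consider a family of slices over $X$, where $\dim X\leq k$. Let $\eta\in(0,1)$, let $\chi:X\to[0,1]$ be continuous, and let $O_y$ be a neighborhood of $y$ for each $y\in X$. There is a continuous map $\om$ from $X$ to a finite-dimensional subspace of $\cV$, vanishing where $\chi=0$, such that:
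\begin{enumerate}
\item $F_x(\om(x))\leq F_x(0)+C\eta$ for all $x$;
\item if $\chi(x)=1$, then there is $y$ with $x\in O_y$ and
\[
\big(b_1(y)+b_2(y)+\|\om(x)\|_x\big)^3\leq C\big(|F_x(0)-F_x(\om(x))|+\eta\big).
\]
\end{enumerate}
If $X$ is a cube and $\chi\equiv1$, then $\om$ can be taken smooth.
\end{thm}

The last step is the Palais--Smale property.

\begin{thm}\label{T:comp}
Let $(\Sigma,u_j,h_j)$ be slices whose areas converge to a positive number. Suppose that $E(u_j,h_j)-\area(u_j)\to0$ and $b_1(u_j,h_j)\to0$. Then a subsequence bubble converges to a branched minimal surface $v$ with free boundary, whose domain is a pinching of $\Sigma$. If also $b_2(u_j,h_j)\to0$, then $\ind(v)\leq k$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\tilde\gamma^j\in\Omega_\beta$ be any sequence with $\max_x\area(\tilde\gamma^j(x))\leq W+\eta_j$, where $\eta_j\in(0,1)$ and $\eta_j\to0$. Theorem \ref{T:conf}, with $\eta=\eta_j$, gives metrics $\tilde h^j_x$. With $\cV$ the space of all variations on $\Sigma$, we have a family of slices, and $\Lambda=W+2$.

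Choose $\chi=\chi_j$ to be $0$ on $X_0$ and $1$ where $\area(\tilde\gamma^j(x))\geq(W+W_0)/2$. Choose $O_y$ so small that, for $x\in O_y$, the maps $\tilde\gamma^j(x)$ and $\tilde\gamma^j(y)$ differ by at most $\eta_j$ in the norm of \eqref{E:close}, and $e^{-\eta_j}\tilde h^j_y\leq\tilde h^j_x\leq e^{\eta_j}\tilde h^j_y$. Let $\om=(\xi,B)$ be given by Theorem \ref{T:tight}, and define
\[
\gamma^j(x)=\Phi(\tilde\gamma^j(x),\xi(x)),\qquad h^j_x=\tilde h^j_x(e^{B(x)}\cdot,e^{B(x)}\cdot).
\]
Scaling $\xi$ to zero shows that $\gamma^j\in\Omega_\beta$. We have
\begin{equation}\label{E:chain}
\area(\gamma^j(x))\leq F_x(\om(x))\leq F_x(0)+C\eta_j\leq\area(\tilde\gamma^j(x))+C\eta_j\leq W+C\eta_j ,
\end{equation}
where $C$ may increase along the line. Since $F_x(\om(x))=E(\gamma^j(x),h^j_x)$, the maximal energies tend to $W$.

Suppose $\area(\gamma^j(x_j))\to W$ along a subsequence. Then every term in \eqref{E:chain} tends to $W$, and $\chi_j(x_j)=1$ for large $j$. By Theorem \ref{T:tight}(2), $\|\om(x_j)\|\to0$, and there are $y_j$ with $x_j\in O_{y_j}$ at which $b_1+b_2\to0$. Theorem \ref{T:comp} applies to the slices $(\tilde\gamma^j(y_j),\tilde h^j_{y_j})$ and gives a limit $v$ with $\area(v)=W$ and $\ind(v)\leq k$. By \eqref{E:close} and the choice of $O_y$, the slices $(\gamma^j(x_j),h^j_{x_j})$ bubble converge to the same $v$.

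Such $x_j$ exist by the definition of $W$. So the slices $\tilde\gamma^j(y_j)$ prove the last assertion.
\end{proof}

\section{Conformal structures}\label{S:conf}

\begin{proof}[Proof of Theorem \ref{T:conf}]
Fix a metric $g_0$ on $\Sigma$. Conformal classes correspond to fields $A$ of positive symmetric endomorphisms with $\det A=1$, through $h=g_0(A^{-1}\cdot,\cdot)$. If $G$ is the endomorphism representing the metric induced by $u$, then
\[
E(u,h)=\tfrac12\int\tr(AG),\qquad \area(u)=\int\sqrt{\det G}.
\]
The choice $A=\sqrt{\det(G+\eps I)}\,(G+\eps I)^{-1}$ gives $\frac12\tr(AG)\leq\sqrt{\det(G+\eps I)}$, and the integral of the right side tends to $\area(u)$ as $\eps\to0$. Replace $A$ by $I$ where $|G|$ is very large, and then mollify $\log A$. By dominated convergence, we obtain a smooth $A$ whose energy is less than $\area(u)+\eta$.

This strict inequality persists for maps near $u$. So there are finitely many smooth fields $A_i$, and a partition of unity $\lambda_i$ on $X$, such that $A_i$ works for $\gamma(x)$ whenever $\lambda_i(x)>0$. The integral $\int\tr(AG)$ is linear in $A$, so $\sum\lambda_i(x)A_i$ satisfies the same inequality. Its determinant is at least $1$, by Minkowski's inequality. Normalizing the determinant can only decrease the integral.
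\end{proof}

\section{Construction of the tightening process}\label{S:tight}

\begin{proof}[Proof of Theorem \ref{T:tight}]
{\bf Step 1: reduction to finite dimensions.}
For each $y\in X$ we choose $\om_{y,0},\dots,\om_{y,k+1}\in\cV$ with $\|\om_{y,a}\|_y\leq1$. The first satisfies $\ell_y(\om_{y,0})\geq b_1(y)-\eta$. If $b_2(y)\leq2\eta$, the others are zero. Otherwise they form an Auerbach basis of a space on which $Q_y\leq-(b_2(y)-\eta)\|\cdot\|_y^2$. This means that $\|\sum_{a\geq1}c_a\om_{y,a}\|_y\geq\max|c_a|$. Shrink $O_y$ so that, for $x\in O_y$,
\[
\|\om_{y,a}\|_x\leq2,\quad \ell_x(\om_{y,0})\geq b_1(y)-2\eta,\quad
Q_x\Big(\sum_{a\geq1}c_a\om_{y,a}\Big)\leq-\frac{(b_2(y)-2\eta)_+}{k+1}\sum_{a\geq1}c_a^2 .
\]
Since $\dim X\leq k$, there is a finite partition of unity $\lambda_i$, with $\lambda_i$ supported in $O_{y_i}$, such that at most $k+1$ of the $\lambda_i$ are nonzero at any point. For $c=(c_{ia})\in\R^d$ put
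\[
T_xc=\sum_{i,a}\lambda_i(x)\,c_{ia}\,\om_{y_i,a}.
\]
Then $\|T_xc\|_x\leq2\sqrt{k+2}\,|c|$. The dimension $d$ may be large, but no constant will depend on it.

Define $g_x\in\R^d$ and a symmetric matrix $A_x$ by $\langle g_x,c\rangle=\ell_x(T_xc)$ and $\langle A_xc,c\rangle=Q_x(T_xc)$. They are continuous in $x$. By \eqref{E:taylor}, $|g_x|+\|A_x\|\leq C$, and for $|c|\leq1/C$,
\begin{equation}\label{E:model}
F_x(T_xc)-F_x(0)\leq\langle g_x,c\rangle+\tfrac12\langle A_xc,c\rangle+C|c|^3+C\eta .
\end{equation}
Let $\alpha_x$ be the negative part of the $(k+1)$-th lowest eigenvalue of $A_x$. For each $x$ there is $i$ with $\lambda_i(x)\geq1/(k+1)$. Testing with vectors supported in the $i$-th block gives
\begin{equation}\label{E:detect}
b_1(y_i)+b_2(y_i)\leq C(|g_x|+\alpha_x+\eta).
\end{equation}
Inequalities \eqref{E:model} and \eqref{E:detect} survive perturbations of $g$ and $A$ of size $\eta$. We may therefore assume that $g$ and $A$ are Lipschitz on $X$.

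{\bf Step 2: general position.}
Let $P_x=(-A_x-\frac12\alpha_xI)_+$ be the positive part of the indicated matrix. It is Lipschitz in $x$, and it has rank at least $k+1$ where $\alpha_x>0$. Consider the set of $z\in\R^d$ such that $P_x(g_x+z)=0$ for some $x$ with $\alpha_x>0$.

Near such an $x$, some minor of $P_x$ of order $k+1$ is invertible. The equation then expresses $k+1$ coordinates of $z$ as locally Lipschitz functions of $x$ and the other $d-k-1$ coordinates. So the set has Hausdorff dimension at most $d-1$. After adding to $g$ a constant vector of length less than $\eta$, we may assume that $P_xg_x\neq0$ wherever $\alpha_x>0$.

At these points put $e_x=P_xg_x/|P_xg_x|$. The matrix $P_x$ is nonnegative, commutes with $A_x$, and has its range in the spectral subspace where $A_x\leq-\alpha_x/2$. Hence
\begin{equation}\label{E:signs}
\langle g_x,e_x\rangle\geq0,\qquad\langle A_xg_x,e_x\rangle\leq0,\qquad\langle A_xe_x,e_x\rangle\leq-\alpha_x/2 .
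\end{equation}

{\bf Step 3: descent.}
For a small constant $\kappa>0$, put
\[
\kappa_x=\kappa\chi(x),\qquad c_x=-\kappa_x(g_x+\alpha_xe_x),\qquad\om(x)=T_xc_x .
\]
Here $\alpha_xe_x$ is extended by zero, so $c_x$ is continuous. By \eqref{E:model} and \eqref{E:signs},
\begin{align*}
F_x(\om(x))-F_x(0)&\leq-\kappa_x|g_x|^2+C\kappa_x^2|g_x|^2-\tfrac14\kappa_x^2\alpha_x^3+C\kappa_x^3(|g_x|^3+\alpha_x^3)+C\eta\\
&\leq-\tfrac18\kappa_x^2(|g_x|^2+\alpha_x^3)+C\eta ,
\end{align*}
provided $\kappa$ is small in terms of $C$. This proves (1). Since $|g_x|\leq C$ and $\|\om(x)\|_x\leq C(|g_x|+\alpha_x)$, it also gives (2), in view of \eqref{E:detect}. For the last assertion, take the $\lambda_i$ smooth and approximate $c_x$ within $\eta$ by a smooth map.
\end{proof}

\section{Compactness of maximal slices}\label{S:comp}

We prove Theorem \ref{T:comp}. We pass to subsequences without comment.

\subsection{Reflection}
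Let $S_j$ be the complex double of $(\Sigma,h_j)$. It is a closed, possibly disconnected Riemann surface with an antiholomorphic involution $\sigma_j$ such that $S_j/\sigma_j=\Sigma$ and $\Fix\sigma_j=\partial\Sigma$. Lift $u_j$ to $S_j$, and let $m_j$ be the measure $|du_j|^2dA$. We refer to $m_j$ as \emph{mass}.

Call an open set $O\subset S_j$ \emph{admissible} in either of two cases. In the first, $O$ misses $\Fix\sigma_j$, and we put $s=1$ on $O$. In the second, $O$ is invariant and $O\setminus\Fix\sigma_j$ is a disjoint union of two open sets $O^\pm$ exchanged by $\sigma_j$; we put $s=\pm1$ on $O^\pm$.

Let $\rho:\cN\to\R^L$ be a smooth map that equals the nearest point projection onto $\Gamma$ near $\Gamma$. On an admissible set define
\[
U_j=\big(\rho(u_j),\ s\,(u_j-\rho(u_j))\big).
\]
This is a variant of the reflection used in \cite{Sch,LSZ}. The map $U_j$ is in $W^{1,2}$, because its second part vanishes on $\Fix\sigma_j$. It is uniformly bounded, $|dU_j|$ is comparable to $|du_j|$, and $J(u_j)\leq2J(U_j)$. Since $E-\area\to0$,
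\begin{equation}\label{E:qc}
|dU_j|^2\leq CJ(U_j)+e_j,\qquad e_j\geq0,\qquad\int e_j\to0 .
\end{equation}

\begin{lemma}\label{L:refl}
There are numbers $\delta_j\to0$ such that, for every Lipschitz function $\zeta$ with compact support in an admissible set,
\begin{equation}\label{E:refl}
\Big|\int\langle dU_j,d\zeta\rangle\Big|\leq C\int|\zeta|\,dm_j+\delta_j\big(\|\zeta\|_\infty+\|d\zeta\|_2\big).
\end{equation}
\end{lemma}

\begin{proof}
Each component of the integral on the left has the form $\int_\Sigma\langle d(\varphi\circ u_j),d\tilde\zeta\rangle$. Either $\varphi$ is a component of $\rho$ and $\tilde\zeta$ is the sum of $\zeta$ over the two sheets, or $\varphi$ is a component of $\mathrm{id}-\rho$ and $\tilde\zeta$ is the sum of $s\zeta$. In the first case $\nabla\varphi$ is tangent to $\Gamma$ along $\Gamma$. In the second, $\tilde\zeta=0$ on $\partial\Sigma$. So \eqref{E:first} applies to $Y=\tilde\zeta\,\nabla\varphi(u_j)$. It remains to note that
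\[
\langle du_j,dY\rangle=\langle d(\varphi\circ u_j),d\tilde\zeta\rangle+O(|\tilde\zeta||du_j|^2).\qedhere
\]
\end{proof}

We will combine \eqref{E:refl} with the identity
\begin{equation}\label{E:cut}
\int\nabla(\chi V)\cdot\nabla\zeta=\int\nabla V\cdot\nabla(\chi\zeta)-\int\zeta\,\nabla\chi\cdot\nabla V+\int V\,\nabla\chi\cdot\nabla\zeta .
\end{equation}

\subsection{Strong convergence and necks}
The next two lemmas hold for a sufficiently small constant $\eps_0>0$.

\begin{lemma}\label{L:local}
Let $\phi_j:D\to S_j$ be embeddings of the unit disk such that the pulled back conformal structures converge smoothly to the standard one. Assume that either the images miss $\Fix\sigma_j$, or $\sigma_j\phi_j(z)=\phi_j(\bar z)$. Suppose that $\phi_j^*m_j\rightharpoonup m$ and that $u_j\circ\phi_j$ converges weakly in $W^{1,2}$. Then every atom of $m$ has mass at least $\eps_0$, and the convergence is strong in $W^{1,2}_{loc}$ away from the atoms.
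\end{lemma}

\begin{proof}
We omit $\phi_j$ from the notation. Locally, the change of conformal structure can be absorbed in $e_j$ and $\delta_j$, so \eqref{E:qc} and \eqref{E:refl} hold for the Euclidean metric. Let $U$ be the weak limit of $U_j$. It satisfies \eqref{E:refl} with $m$ in place of $m_j$ and with no $\delta_j$ term. Put $V_j=U_j-U$, and let $\nu$ be the weak limit of $|\nabla V_j|^2dx$.

Fix $\chi\in C_c^\infty(D)$ with $0\leq\chi\leq1$. We have $V_j\to0$ in $L^2$. By \eqref{E:cut}, the map $w_j=\chi V_j$ satisfies \eqref{E:hyp} with $\delta=o(1)$ and
\[
a=C\int\chi\,dm+\int|\nabla\chi||\nabla V_j|+o(1).
\]
Convolution with $K$ maps bounded sets of measures to precompact subsets of $L^1_{loc}$. So the representation in Theorem \ref{T:ineq} shows that $\nabla w_j\to0$ in $L^1$. Since $\chi$ is arbitrary, $\nabla V_j\to0$ in $L^1_{loc}$. The middle term of $a$ therefore tends to zero, and Theorem \ref{T:ineq} gives
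\[
\limsup\int\chi^2J(V_j)=\limsup\int J(w_j)\leq C\Big(\int\chi\,dm\Big)^2 .
\]

On the set $\{|\nabla V_j|\leq1\}$, the integral of $\chi^2|\nabla V_j|^2$ tends to zero. The complementary set has measure tending to zero in the support of $\chi$. There we use the consequence
\[
|\nabla V_j|^2\leq C\big(J(V_j)+e_j+|\nabla U||\nabla V_j|+|\nabla U|^2\big)
\]
of \eqref{E:qc}; the integrals of the last three terms tend to zero. We conclude that
\begin{equation}\label{E:reverse}
\int\chi^2\,d\nu\leq C\Big(\int\chi\,dm\Big)^2 .
\end{equation}
In particular, $m(\{x\})\leq C\nu(\{x\})\leq Cm(\{x\})^2$, which bounds the atoms from below.

Now take a compact set containing no atom, and cover it by small disks $D_i$ of equal radius whose doubles have bounded overlap. By \eqref{E:reverse}, its $\nu$-measure is at most $C\sum m(2D_i)^2\leq C\max_im(2D_i)$. This tends to zero with the radius. So $\nu=0$ away from the atoms.
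\end{proof}

\begin{lemma}\label{L:neck}
Let $\mathcal C_j=[t_j^-,t_j^+]\times S^1$ be cylinders conformally embedded in admissible sets, with $m_j(\mathcal C_j)\leq\eps_0$. Suppose that the two end zones of $\mathcal C_j$ of length $T_j$ have mass tending to zero, where $T_j\to\infty$. Then $m_j(\mathcal C_j)\to0$.
\end{lemma}

\begin{proof}
Let $\chi_j(t)$ vanish at the two ends, be linear in the end zones, and equal $1$ between them. Then $\|d\chi_j\|_2\to0$. Regard $\mathcal C_j$ as a planar annulus, and extend $w_j=\chi_jU_j$ by zero. Since $U_j$ is bounded, \eqref{E:refl} and \eqref{E:cut} give \eqref{E:hyp} with $a=Cm_j(\mathcal C_j)+o(1)$ and $\delta=o(1)$. By \eqref{E:qc} and Theorem \ref{T:ineq},
\[
m_j(\mathcal C_j)\leq C\int J(w_j)+o(1)\leq Cm_j(\mathcal C_j)^2+o(1).
\]
This proves the lemma if $C\eps_0<1$.
\end{proof}

\subsection{Bubble convergence}\label{SS:bubble}
A \emph{decomposition} consists of a closed Riemann surface $S$ with an antiholomorphic involution $\sigma$, a finite invariant set $Z\subset S$, and equivariant embeddings $\phi_j:\Omega_j\to S_j$ with the following properties.
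\begin{itemize}
\item $\Omega_j$ is the complement of disjoint disks about the points of $Z$, whose radii tend to zero.
\item The pulled back conformal structures converge in $C^\infty_{loc}(S\setminus Z)$ to that of $S$.
\item The components of $S_j\setminus\phi_j(\Omega_j)$, which we call \emph{gaps}, are disks and annuli.
\end{itemize}
We are always free to let the radii tend to zero more slowly.

A decomposition exists by Deligne--Mumford compactness \cite[Chapter IV]{Hum}. Indeed, mark an invariant set of fixed finite cardinality whose complement is hyperbolic. The thick parts of the hyperbolic metrics converge smoothly, and the thin parts are cusps and collars. The isometries $\sigma_j$ converge to an involution $\sigma$. To make $\phi_j$ equivariant, replace it by the geodesic midpoint of $\phi_j$ and $\sigma_j\phi_j\sigma$.

Given a decomposition, let $m$ be the limit of $\phi_j^*m_j$ on $S\setminus Z$. By Lemma \ref{L:local} it has finitely many atoms, which we add to $Z$. Then $u_j\circ\phi_j$ converges strongly in $W^{1,2}_{loc}(S\setminus Z)$. We call $m(S\setminus Z)$ the \emph{captured mass}.

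Choose two exhaustions, both so slow that the masses of their images tend to the captured mass, and with the ratio of their radii tending to infinity. We use the smaller exhaustion. Each boundary circle of a gap then has a collar inside the gap whose modulus tends to infinity and whose mass tends to zero.

From each disk gap remove one point outside the collar, fixed by $\sigma_j$ if the gap is invariant. Every gap is now conformally a flat cylinder, finite or half-infinite. By Gr\"otzsch's modulus theorem, the collars contain end zones whose lengths tend to infinity. On an invariant gap we can choose the coordinates so that $\sigma_j(t,\theta)$ is $(t,-\theta)$, $(-t,\theta)$ or $(-t,\theta+\pi)$. Thus the interior of each gap is admissible.

\medskip
\noindent{\it Claim. If the mass of some gap $G_j$ does not tend to zero, there is a decomposition whose captured mass is larger by at least $\eps_0/2$.}
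\medskip

Let $r_j>0$ be the infimum of $1$ and of the radii of the flat balls in $G_j$ of mass at least $\eps_0/2$.

{\bf Case 1:} $\inf r_j>0$. We first find $t_j$ such that the mass of $[t_j,t_j+1]\times S^1$ stays bounded away from zero. Suppose instead that the largest mass $s_j$ of a subcylinder of length one tends to zero. Then $G_j$ contains a subcylinder whose mass lies between $c/2$ and $c$, for a fixed $c\in(0,\eps_0)$. Choosing $T_j\to\infty$ with $T_js_j\to0$, we contradict Lemma \ref{L:neck}.

The distance from $t_j$ to the ends of $G_j$ tends to infinity. Add to $S$ the sphere $(\R\times S^1)\cup\{\pm\infty\}$, with $\pm\infty\in Z$ and $\phi_j(t,\theta)=(t+t_j,\theta)$ on slowly growing domains. If $\sigma_j$ preserves the gap and reverses $t$, and $t_j$ is bounded, we take $t_j=0$. The new piece is then either invariant or disjoint from its mirror image. In the latter case we add the mirror image too.

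The limit measure on the new cylinder is nonzero. It has no atoms, by Lemma \ref{L:local} and the bound on $r_j$. Its total mass exceeds $\eps_0/2$, since otherwise Lemma \ref{L:neck} would apply to slowly growing cylinders centered at $t_j$ and show that it vanishes.

{\bf Case 2:} $r_j\to0$. Choose $y_j$ with $m_j(B_{2r_j}(y_j))\geq\eps_0/2$. Let $d_j$ be the distance from $y_j$ to $\sigma_jy_j$, with $d_j=\infty$ if the gap is not invariant. If $d_j\to0$, the midpoint $p_j$ of these two points is fixed by $\sigma_j$. We add the following spheres, together with the mirror images of those that are not invariant.
\begin{enumerate}
\item[(i)] The cylinder at the height of $y_j$, as in Case 1. We put in $Z$ the limit of $y_j$, and that of $\sigma_jy_j$ if it lies on this cylinder.
\item[(ii)] Only if $d_j\to0$ and $d_j/r_j\to\infty$: the sphere $\mathbf C\cup\{\infty\}$ with $\phi_j(z)=p_j+d_jz$. We put in $Z$ the point $\infty$ and the limits of $y_j$ and $\sigma_jy_j$.
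\item[(iii)] The sphere $\mathbf C\cup\{\infty\}$ with $\phi_j(z)=y_j+r_jz$ and $\infty\in Z$. If $d_j/r_j$ is bounded, we use the center $p_j$ instead of $y_j$.
\end{enumerate}
On slowly growing domains these embeddings have disjoint images, and the gaps are again disks and annuli. On the last sphere, the limit measure has mass at least $\eps_0/2$. Its atoms have mass at most $\eps_0/2$, by the definition of $r_j$, so there are none. This proves the claim.

\medskip
The total mass is bounded, so after finitely many steps the masses of all gaps tend to zero. The maps $\phi_j$ descend to $S/\sigma$, and we obtain bubble convergence to a map $v\in W^{1,2}(S/\sigma,\cN)$. Let $\Sigma'$ be the union of the components on which $v$ is not constant. Cutting $\Sigma$ along the frontier of $\phi_j(\Omega_j)/\sigma_j$ shows that $\Sigma'$ is a pinching of $\Sigma$.

Strong convergence and \eqref{E:qc}'s hypothesis $E-\area\to0$ imply that $v$ is weakly conformal. Its trace lies in $\Gamma$. Let $\xi$ be a smooth variation supported in $\Sigma'\setminus Z$. Transplant it by $\phi_j$ and use $b_1\to0$ to get
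\[
\int\big\langle dv,d\big(P_\Gamma(v)\xi'+P_{\cN}(v)\xi''\big)\big\rangle=0 .
\]
Since $Z$ has zero capacity, this extends by approximation to all bounded $\xi\in W^{1,2}$ with $\xi''=0$ on $\partial\Sigma'$. By \eqref{E:xiY}, $v$ is weakly harmonic with free boundary. A weakly conformal, weakly harmonic map from a surface with free boundary on a smooth closed submanifold is smooth in the interior \cite{Hel} and up to the boundary \cite{Sch}. So $v$ is a branched minimal surface with free boundary.

\subsection{The index bound}
Suppose $\ind(v)\geq k+1$. Then the second variation of area is negative definite on a $(k+1)$-dimensional space of fields $Y$, all supported in one compact subset of $\{dv\neq0\}\setminus Z$.

Put $v_s=\Phi(v,s\xi(Y))$, and let $g_s$ be the metric induced by $v_s$. Let $B(Y)$ be the symmetric endomorphism with $\dot g_0=2g_0(B(Y)\cdot,\cdot)$. It is linear in $Y$, and
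\[
g_s=g_0(e^{sB(Y)}\cdot,e^{sB(Y)}\cdot)+O(s^2).
\]
The difference between the energy density and the area density is half the squared difference of the two singular values of the differential. Since $g_0$ is conformal to $h'$, it follows that
\[
E\big(v_s,h'(e^{sB(Y)}\cdot,e^{sB(Y)}\cdot)\big)=\area(v_s)+O(s^4).
\]
Thus $Q$ is negative definite on the space of variations $\om(Y)=(\xi(Y),B(Y))$ of $(v,h')$.

Transplant these variations by $\phi_j$, and extend them by zero. Their norms remain bounded. The integrand of $Q$ is a polynomial of degree two in the differential of the map, and its coefficients are bounded continuous functions of the map and of the conformal structure. By strong convergence, the forms $Q$ of $(u_j,h_j)$ therefore converge on this finite-dimensional space to that of $(v,h')$. Hence $\liminf b_2(u_j,h_j)>0$. This completes the proof of Theorem \ref{T:comp}. \qed

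\section{Sweepouts of varying topology}\label{S:vary}

We use three facts from real algebraic geometry.
\begin{enumerate}
\item[(A1)] Every closed smooth manifold is diffeomorphic to a smooth semialgebraic submanifold of a Euclidean space (Nash; see \cite[Chapter 14]{BCR}).
\item[(A2)] A semialgebraic family of pairs of sets contains finitely many homeomorphism types, each with finite Betti numbers (Hardt; see \cite[Chapter 9]{BCR}).
\item[(A3)] The members $A$ of dimension at most $d$ of a semialgebraic family satisfy $\mathcal H^d(A\cap B_r)\leq Cr^d$ for all balls $B_r$, with $C$ depending only on the family \cite[Chapter 5]{YC}.
\end{enumerate}

\begin{lemma}\label{L:slicing}
Every compact smooth manifold $M$ of dimension $k+2$ has a slicing.
\end{lemma}

\begin{proof}
Apply (A1) to the double of $M$, and approximate a defining function of $M$ in $C^1$ by a polynomial. This realizes $M$ as a semialgebraic set. Let $P$ be either the double or $\partial M$, and let $p=\dim P$.

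Polynomial maps of degree at most $2k+1$ realize arbitrary $1$-jets at any $k+1$ distinct points of $P$. Consider the condition that the $k+1$ values agree and that all $k+1$ differentials have rank less than $k$. It defines a finite union of submanifolds of codimension at least
\[
k^2+(k+1)(p-k+1)=(k+1)p+1 .
\]
This exceeds the dimension of $P^{k+1}$. By Sard's theorem, for almost every such polynomial map $f$, each fiber contains at most $k$ critical points of $f|_P$.
\end{proof}

Fix a slicing. By (A3), the Euclidean area of $\Sigma_x^*\cap B_r$ is at most $Cr^2$, uniformly in $x$. The next lemma is proved by the filling argument of Almgren and Gromov \cite{Gro}.

\begin{lemma}\label{L:positive}
If $(u_0)_*[M]\neq0$ in $H_{k+2}(\cN,\Gamma;\Z_2)$, then $W>0$.
\end{lemma}

\begin{proof}
We use rectifiable chains mod $2$, modulo chains in $\Gamma$. Apply the deformation theorem \cite{FF,Fle} to a triangulation of $(\cN,\Gamma)$. It gives $c_0,C_0>0$ such that every relative cycle $T$ with $\mathbf M(T)<c_0$ is the relative boundary of a chain of mass at most $C_0\mathbf M(T)$.

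Suppose that $u$ is homotopic to $u_0$ and that all its slices have area at most $\eps$. Take a cubical grid in $\R^k$ whose faces $\tau$ are transverse to $f$ and to $f|_{\partial M}$; almost every translate of a given grid has this property. Put $T_\tau=u_\#[f^{-1}(\tau)]$, so that $\partial T_\tau=\sum_{\tau'\subset\partial\tau}T_{\tau'}$, where $\tau'$ runs over the facets of $\tau$.

If the grid is fine enough, then $\mathbf M(T_\tau)\leq\eps$ for all $\tau$. For vertices this is the assumption. For the other faces, note that each fiber $f^{-1}(y)$ has Hausdorff dimension at most two. So it is covered by finitely many open balls with radii $r_i\leq1$ and $\sum r_i^3$ as small as we please. These balls also cover $f^{-1}(\tau)$ for all faces $\tau$ in a neighborhood of $y$. If $\dim\tau\geq1$, then (A3) bounds $\mathbf M(T_\tau)$ by $C(u,f)\sum r_i^3$. Compactness of $f(M)$ gives the assertion.

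If $\eps$ is small in terms of $c_0$, $C_0$ and $k$, we can construct chains $R_\tau$ by induction on $\dim\tau$ such that
\[
\partial R_\tau=T_\tau+\sum_{\tau'\subset\partial\tau}R_{\tau'},\qquad\mathbf M(R_\tau)\leq C\eps .
\]
Indeed, the right side of the equation is a relative cycle of small mass. We take $R_\tau=0$ when $\tau$ misses $f(M)$. Now sum over the $k$-dimensional faces. Each $R_{\tau'}$ occurs twice, so $u_\#[M]$ is a relative boundary. This is a contradiction.
\end{proof}

\begin{lemma}\label{L:fibers}
Let $u:(M,\partial M)\to(\cN,\Gamma)$ be smooth, let $\eta>0$, and let $X$ be a cube containing $f(M)$. The area and the varifold of $u|_{\Sigma_x^*}$ are continuous in $x$. There is a family of slices $(\Sigma_x,u_x,h_x)$ over $X$, in the sense of Definition \ref{D:family}, such that:
\begin{enumerate}
\item $\Sigma_x$ is obtained from $\Sigma_x^*$ by adding finitely many points, and $u_x$ extends $u|_{\Sigma_x^*}$;
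\item the $\Sigma_x$ have finitely many diffeomorphism types, depending only on $(M,f)$;
\item $E(u_x,h_x)\leq\area(u_x)+\eta$;
\item $\cV$ consists of the smooth pairs $(\xi,B)$ with compact support in $M\setminus\cS$, where $\xi''=0$ on $\partial M$ and $B$ is a field of endomorphisms of $\ker df$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $y$, and take balls of radius $r$ about the finitely many points of $\cS\cap f^{-1}(y)$. The area of any fiber inside them is $O(r^2)$. Outside them, and over a neighborhood of $y$, the maps $f$ and $f|_{\partial M}$ are submersions, so integrals over the fibers vary continuously. This proves the first assertion.

Give $M$ the metric $u^*g_{\cN}+\eps g_M$, where $g_M$ is the Euclidean metric, and let $h_x$ be its restriction to $\Sigma_x^*$. The map $u$ is then $1$-Lipschitz, so
\[
E(u|_{\Sigma_x^*},h_x)\leq\area(\Sigma_x^*,h_x)\leq\area(u|_{\Sigma_x^*})+C(u,f)\sqrt\eps .
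\]
This gives (3) for small $\eps$.

By (A2), the pairs $(\Sigma_x^*,\partial\Sigma_x^*)$ have finitely many homeomorphism types, and their complex doubles have finite topological type. Each end of a double is therefore conformally an annulus or a punctured disk. By the quadratic area bound, logarithmic cutoffs of the distance to $\cS\cap f^{-1}(x)$ have compact support in $\Sigma_x^*$, tend to $1$, and have Dirichlet energy tending to zero. So every end is a punctured disk.

Fill in the punctures and divide by the involution. We obtain a compact surface $\Sigma_x$ with a conformal structure, and (2) holds. We replace $h_x$ by a smooth metric in this conformal class. Each end converges in $M$ to a single point of $\cS$, so $u$ extends continuously to $\Sigma_x$. The extension has finite energy and maps $\partial\Sigma_x$ into $\Gamma$.

Finally, use local product coordinates for $f$ on $M\setminus\cS$ and a partition of unity. They show that $\|\om\|_x$, $\ell_x(\om)$ and $Q_x(\om)$ are continuous for $\om\in\cV$. They also show that every smooth variation with compact support in $\Sigma_x^*$ extends to an element of $\cV$.
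\end{proof}

\begin{proof}[Proof of Theorem \ref{T:vary}]
We have $W>0$ by Lemma \ref{L:positive}. Let $\tilde u^j$ be homotopic to $u_0$, with all slices of area at most $W+\eta_j$, where $\eta_j\to0$. Apply Lemma \ref{L:fibers} with $\eta=\eta_j$. Choose $O_y$ so that, for $x\in O_y$, the slices at $x$ and $y$ are $\eta_j$-close in area and in varifold distance. Theorem \ref{T:tight}, with $\chi\equiv1$, gives a smooth map $\om=(\xi,B):X\to\cV$. Define
\[
u^j(p)=\Phi\big(\tilde u^j(p),\ \xi(f(p))(p)\big),\qquad p\in M.
\]
This is a smooth map of pairs, homotopic to $\tilde u^j$, and its slices satisfy the analogue of \eqref{E:chain}.

Suppose that the slices of $u^j$ at $x_j$ have areas tending to $W$. As in the proof of Theorem \ref{T:main}, $\|\om(x_j)\|_{x_j}\to0$, and there are $y_j$ with $x_j\in O_{y_j}$ such that $b_1+b_2\to0$ for the slices of $\tilde u^j$ at $y_j$. Along a subsequence, the surfaces $\Sigma_{y_j}$ are all diffeomorphic. Theorem \ref{T:comp} gives a limit $v$ of area $W$ and index at most $k$, whose domain is a pinching of $\Sigma_{y_j}$. By \eqref{E:close} and the choice of $O_y$, the slices of $u^j$ at $x_j$ converge to $v$ as varifolds.
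\end{proof}

\section{Modifications for the proof of Theorem \ref{T:plateau} and discussions}\label{S:plateau}

We now take $P_\Gamma=0$ and $\rho=0$. Variations then leave the boundary values unchanged, so they preserve monotonicity. Sections \ref{S:conf} and \ref{S:tight}, and the deduction in Section \ref{S:over}, apply as they stand. It remains to adapt Theorem \ref{T:comp}.

We add to $m_j$ the length measure $\lambda_j$ of $u_j|_{\partial\Sigma}$, whose total mass is the length of $\Gamma$. Let $l_0$ be the length of the shortest component of $\Gamma$, and require $\eps_0<l_0/4$. Nothing changes on sets that miss $\Fix\sigma_j$. On a symmetric set we do not reflect. We work with $u_j$ on one half, where \eqref{E:refl} holds for test functions supported away from the boundary.

\subsection*{Modification for Theorem \ref{T:ineq}}
Let $w\in W^{1,2}$ be defined on the upper half plane $\mathbf H$ and have bounded support. Suppose that its trace has total variation $l$ and that \eqref{E:hyp} holds for $\zeta\in C_c^\infty(\mathbf H)$. Then
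\begin{equation}\label{E:half}
\int_{\mathbf H}J(w)\leq C\big((a+l)^2+\delta^2+\delta\|\nabla w\|_2\big).
\end{equation}

To see this, write $\Delta w=\mu+\Div G$ as before, now with $G$ the gradient of a function with zero trace. Extend $\nabla w-G$ to the lower half plane as the gradient of the odd reflection. The divergence of the extended field is $\mu$ minus its mirror image. Its curl is $\pm2\,dw|_{\R}$. Therefore
\[
\nabla w-G=\int_{\mathbf H}\big(K(\cdot-y)-K(\cdot-\bar y)\big)\,d\mu(y)\pm2\int_{\R}K^\perp(\cdot-t)\,dw(t).
\]
Wedge products of two kernels of the same kind are controlled by \eqref{E:kernel}. For the mixed products, use
\[
\int_{\R^2}|K(x-y)-K(x-\bar y)|\,|K(x-t)|\,dx=\frac1{4\pi^2}\int_{\R^2}\frac{|y-\bar y|\,dx}{|x-y||x-\bar y||x-t|}\leq C .
\]
Indeed, we may scale so that $y=i$. The bound is then uniform in $t\in\R$, because $t$ stays away from $\pm i$ and $(|x-i||x+i|)^{-1}\in L^{3/2}$. This proves \eqref{E:half}.

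\subsection*{Modification for Lemma \ref{L:local}}
Let $u$ and $\lambda$ be the limits of $u_j$ and $\lambda_j$ on a half disk. The traces converge in $L^2_{loc}$, and the length measure of the trace of $u$ is at most $\lambda$. So the trace of $\chi(u_j-u)$ has total variation at most $2\int\chi\,d\lambda+o(1)$. The interior argument gives convergence of the gradients in measure. With \eqref{E:half}, we obtain \eqref{E:reverse} as before.

It remains to bound the atoms of $\lambda$ from below. By the Courant--Lebesgue lemma, about any boundary point there is a half circle, with radius between $r^2$ and $r$, whose image under $u_j$ has length at most $C|\log r|^{-1/2}$. Its diameter is mapped monotonically onto an arc of $\Gamma$ with nearby endpoints. Since $\Gamma$ consists of rectifiable Jordan curves, the length of this arc is either $o(1)$ or at least $l_0-o(1)$ as $r\to0$, uniformly in $j$. So every atom of $\lambda$ has mass at least $l_0$. At the other points $m(\{x\})\leq C\nu(\{x\})$, and the proof concludes as before.

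\subsection*{Modification for Lemma \ref{L:neck}}
A cylinder of mass at most $\eps_0$ contains no boundary circle. So the only new case is a strip $[t_j^-,t_j^+]\times[0,\pi]$ whose long sides lie in $\partial\Sigma$. In each end zone, choose a transversal segment whose image has length tending to zero.

Between these segments, the two sides are mapped to arcs of $\Gamma$ with disjoint interiors and with lengths at most $\eps_0$. Corresponding endpoints of the two arcs approach each other. If one of the lengths stayed bounded away from zero, both arcs would converge to the shorter arc between the same two distinct points, and they would overlap. So both lengths tend to zero.

Let $q_j$ be a boundary value of $u_j$ on the strip. Then the trace of $w_j=\chi_j(u_j-q_j)$ has total variation tending to zero. The rest of the proof is the same, with \eqref{E:half} in place of Theorem \ref{T:ineq}.

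\subsection*{The boundary values of the limit}
The construction of Section \ref{SS:bubble} now applies, and the gaps carry neither energy nor length in the limit. Away from $Z$ the boundary values converge locally uniformly, because $\lambda$ has no atoms there. Thus $v$ maps the components of $\partial(S/\sigma)\setminus Z$ monotonically into $\Gamma$. Their images have disjoint interiors, and their union is dense in $\Gamma$.

The trace of $v$ lies in $BV\cap H^{1/2}$, so it is continuous. A weakly harmonic map from a surface with continuous trace is continuous up to the boundary \cite{Qin}, so $v$ is continuous. Since no arc of $\Gamma$ is covered twice, each boundary circle is mapped either to a point or monotonically onto a component of $\Gamma$. Each component of $\Gamma$ occurs exactly once.

Suppose $v$ is constant on a boundary arc. It is smooth up to that arc, and $dv=0$ there by conformality. By unique continuation, $v$ is constant on that component of $S/\sigma$. Hence $v$ maps $\partial\Sigma'$ homeomorphically onto $\Gamma$. The proof of the index bound is unchanged. This proves Theorem \ref{T:plateau}. \qed

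\subsection*{Some further discussions}
The upper bound on the index is sharp. By Simons' argument \cite{Sim}, every closed branched minimal surface in the round sphere $S^n$ has index at least $n-2$. So, for $\cN=S^n$, the surface of Corollary \ref{C:exist} is connected and has index exactly $n-2$.

On the other hand, the limits in Theorem \ref{T:main} need not be connected, and index plus nullity can be less than $k$. Let $\cN=S^2\times T^{n-2}$ with the metric $e^{2\psi}g_{S^2}+g_{\mathrm{flat}}$, where $\psi:T^{n-2}\to[0,\infty)$ has a nondegenerate minimum $\psi(0)=0$. Let $\beta$ be the one-parameter sweepout by spheres in $S^2\times\{0\}$ given by the Hopf map. This map is homotopically nontrivial, so $W>0$ \cite{CM}.

The projection onto $S^2\times\{0\}$ is $1$-Lipschitz. Hence there are sweepouts inside $S^2\times\{0\}$ whose maximal areas tend to $W$. Their slices have degree zero, and the total degree is preserved under bubble convergence. Any branched minimal surface arising as a limit of these slices is a union of holomorphic and antiholomorphic branched covers of $S^2\times\{0\}$, and both kinds must occur. The second variation of area on normal fields is
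\[
\int|\nabla Y|^2+2\,\mathrm{Hess}\,\psi(Y,Y)>0 .
\]
Thus every such limit is disconnected and has index and nullity zero, although $k=1$.

\begin{thebibliography}{99}
\bibitem{Alm} F. Almgren, \emph{The theory of varifolds}, mimeographed notes, Princeton, 1965.
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem{CZ} D. R. Cheng and X. Zhou, \emph{Existence of classical minimal surfaces in $4$ and $5$-manifolds}, arXiv:2606.24754.
\bibitem{CM} T. Colding and W. Minicozzi, \emph{Width and finite extinction time of Ricci flow}, Geom. Topol. 12 (2008).
\bibitem{CF} P. Conner and E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.
\bibitem{Cou} R. Courant, \emph{Dirichlet's principle, conformal mapping, and minimal surfaces}, Interscience, 1950.
\bibitem{ES} C. Earle and A. Schatz, \emph{Teichm\"uller theory for surfaces with boundary}, J. Differential Geom. 4 (1970).
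\bibitem{EM} N. Ejiri and M. Micallef, \emph{Comparison between second variation of area and second variation of energy of a minimal surface}, Adv. Calc. Var. 1 (2008).
\bibitem{FG} G. Fang and N. Ghoussoub, \emph{Morse-type information on Palais--Smale sequences obtained by min-max principles}, Comm. Pure Appl. Math. 47 (1994).
\bibitem{FF} H. Federer and W. Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960).
\bibitem{Fle} W. Fleming, \emph{Flat chains over a finite coefficient group}, Trans. Amer. Math. Soc. 121 (1966).
\bibitem{Fra} A. Fraser, \emph{On the free boundary variational problem for minimal disks}, Comm. Pure Appl. Math. 53 (2000).
\bibitem{GZ} R. Gao and M. Zhu, \emph{Existence of disks with prescribed mean curvature and contact angle in arbitrary codimension}, arXiv:2609.28410.
\bibitem{Gro} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983).
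\bibitem{Hel} F. H\'elein, \emph{Harmonic maps, conservation laws and moving frames}, Cambridge University Press, 2002.
\bibitem{Hum} C. Hummel, \emph{Gromov's compactness theorem for pseudo-holomorphic curves}, Birkh\"auser, 1997.
\bibitem{JW} M. Ji and G. Y. Wang, \emph{Minimal surfaces in Riemannian manifolds}, Mem. Amer. Math. Soc. 104 (1993).
\bibitem{LP} P. Laurain and R. Petrides, \emph{Existence of min-max free boundary disks realizing the width of a manifold}, Adv. Math. 352 (2019).
\bibitem{LS} A. Lazer and S. Solimini, \emph{Nontrivial solutions of operator equations and Morse indices of critical points of min-max type}, Nonlinear Anal. 12 (1988).
\bibitem{LSZ} L. Lin, A. Sun and X. Zhou, \emph{Min-max minimal disks with free boundary in Riemannian manifolds}, Geom. Topol. 24 (2020); arXiv:1806.04664.
\bibitem{Lio} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, I}, Rev. Mat. Iberoamericana 1 (1985).
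\bibitem{MN} F. Marques and A. Neves, \emph{Morse index and multiplicity of min-max minimal hypersurfaces}, Camb. J. Math. 4 (2016).
\bibitem{Mic} A. Michelat, \emph{On the Morse index of critical points in the viscosity method}, preprint, 2018.
\bibitem{MT} M. Morse and C. Tompkins, \emph{The existence of minimal surfaces of general critical types}, Ann. of Math. 40 (1939).
\bibitem{Par} T. Parker, \emph{Bubble tree convergence for harmonic maps}, J. Differential Geom. 44 (1996).
\bibitem{Pig} A. Pigati, \emph{The viscosity method for min-max free boundary minimal surfaces}, arXiv:2007.06004.
\bibitem{PR} A. Pigati and T. Rivi\`ere, \emph{A proof of the multiplicity one conjecture for min-max minimal surfaces in arbitrary codimension}, Duke Math. J. 169 (2020).
\bibitem{Pit} J. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.
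\bibitem{Qin} J. Qing, \emph{Boundary regularity of weakly harmonic maps from surfaces}, J. Funct. Anal. 114 (1993).
\bibitem{Riv} T. Rivi\`ere, \emph{Lower semi-continuity of the index in the viscosity method for minimal surfaces}, arXiv:1808.00426.
\bibitem{SU} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. 113 (1981).
\bibitem{Sch} C. Scheven, \emph{Partial regularity for stationary harmonic maps at a free boundary}, Math. Z. 253 (2006).
\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. 110 (1979).
\bibitem{Shi} M. Shiffman, \emph{The Plateau problem for non-relative minima}, Ann. of Math. 40 (1939).
\bibitem{Sim} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968).
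\bibitem{Sto} D. Stolyarov, \emph{Fractional integration of summable functions: Maz'ya's $\Phi$-inequalities}, arXiv:2109.08014.
\bibitem{Str} M. Struwe, \emph{On a free boundary problem for minimal surfaces}, Invent. Math. 75 (1984).
\bibitem{Sun1} Y. Sun, \emph{Morse index bound for minimal two spheres}, arXiv:2002.10603.
\bibitem{Sun2} Y. Sun, \emph{Morse index bound for minimal torus}, arXiv:2111.06922.
\bibitem{Sun3} Y. Sun, \emph{Min-max free boundary minimal surface with genus at least one}, arXiv:2203.06305.
\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\end{thebibliography}

\end{document}
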